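\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\GF}{\mathrm{GF}}
\newcommand{\Z}{\mathbb{Z}}

\title{Girth and Cogirth in Minor-Closed Classes of Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The cogirth of a matroid generalizes both the connectivity of a graph and the minimum distance of a linear code. Computing it, or equivalently the girth of the dual, is NP-hard for binary matroids. Geelen, Gerards, and Whittle conjectured that the problem is solvable in polynomial time in every proper minor-closed class of binary matroids. We prove this with a zero-error randomized algorithm. We also give a deterministic algorithm with run-time $m^{O(\log\log m)}$ on $m$ elements. Both algorithms allow weights and use only an independence oracle. They apply to every minor-closed class that omits a uniform matroid and, for each prime $p$, a $\GF(p)$-representable matroid. We show that these are exactly the minor-closed classes that share two classical properties of graphs: there are polynomially many near-minimum cuts, and sampling at rate $O(\log m/\lambda)$ gives a spanning set, where $\lambda$ is the cogirth. The proofs do not use the matroid minors structure theorem.
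\end{abstract}

\section{Introduction}\label{sec:intro}

Three facts underlie much of the algorithmic theory of graph connectivity. A graph with connectivity $\lambda$ has polynomially many cuts of value $O(\lambda)$ \cite{KS96}. It stays connected when its edges are sampled at rate $\Theta(\log n/\lambda)$ \cite{Kar99}. It contains $\lfloor\lambda/2\rfloor$ edge-disjoint spanning trees \cite{Tut61,NW61}. Each of these statements can be phrased in terms of the rank function of the graphic matroid, so one may ask which other rank functions satisfy them.

Chandrasekaran, Chekuri, Wang, and Zhu \cite{CCWZ25} took this view of hedgegraphs, in which edges are grouped into hedges that fail together. The cut function of a hedgegraph is not submodular. Its connectivity is nevertheless the minimum size of a non-empty quotient (the complement of a closed set) of a polymatroid, and they used this polymatroid to prove sampling and decomposition theorems. In a sequel, Chandrasekaran, Chekuri, and Zhu \cite{CCZ26} studied minimum quotients in minor-closed families of polymatroids. They highlighted the question of which families of matroids make the problem tractable. That question is the subject of this work.

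We fix some terminology. Let $M$ be a matroid with rank function $r$ on a ground set $E$ of $m\ge2$ elements, with positive weights $w$. The \emph{girth} of $M$ is the minimum weight of a circuit. The \emph{cogirth} $\lambda$ is the minimum weight of a cocircuit, or equivalently of a non-empty quotient. A circuit or cocircuit is \emph{$\alpha$-minimum} if its weight is at most $\alpha$ times the girth or cogirth, respectively. As in \cite{CCWZ25}, the \emph{strength} of $M$ is
\[
\kappa:=\min\left\{\frac{w(E\setminus A)}{r(E)-r(A)}: A\subseteq E,\ r(A)<r(E)\right\}.
\]
For the matroid of a connected graph, $\lambda$ is the connectivity and $\lfloor\kappa\rfloor$ is the partition connectivity. For the column matroid of a generator matrix of a linear code, $\lambda$ is the minimum distance.

\paragraph{The Girth Conjecture.}
Computing girth or cogirth is NP-hard in binary matroids \cite{Var97}. Geelen, Gerards, and Whittle \cite{GGW15} conjectured that excluding any one minor removes the hardness: \emph{in every proper minor-closed class of binary matroids, the girth can be computed in polynomial time}. The duals of such a class form another such class, so the conjecture covers cogirth as well. The expected route to it goes through their structure theory, which describes the highly connected members of a class as low-rank perturbations of graphic and cographic matroids. Geelen and Kapadia \cite{GK18} gave randomized algorithms for these perturbations. To our knowledge, a complete proof of the structure theorem has not appeared.

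\paragraph{Beyond Average Degree.}
Results on cuts in graphs and hedgegraphs usually start from the fact that some vertex has at most the average degree. The matroid version of this fact is $\lambda=O(w(E)/r(E))$. It is the hypothesis under which random contraction is analyzed in \cite{Kar98,CCZ26}. The hypothesis already fails for cographic matroids, because cubic graphs can have logarithmic girth. We work with the following much weaker condition.

\begin{definition}
A minor-closed class of matroids is \emph{tame} if it omits at least one uniform matroid and, for every prime $p$, at least one $\GF(p)$-representable matroid.
\end{definition}

Every proper minor-closed class of binary matroids is tame. Members of a tame class need not be representable. If $\cM$ is tame, then so is the class $\cM^*$ of its duals.

\subsection{Results}\label{sec:results}

All constants, including the exponents of polynomials, may depend on the class $\cM$. Algorithms receive an independence oracle and positive rational weights.

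\paragraph{Computing Girth and Cogirth.}
Our main result is a Las Vegas algorithm, that is, a randomized algorithm whose output is always correct.

\begin{restatable}{theorem}{thmmain}\label{thm:main}
Let $\cM$ be a tame class and let $\alpha\ge1$ be a fixed rational. There is a Las Vegas algorithm that, given a weighted matroid in $\cM$, computes its girth and cogirth and lists all its $\alpha$-minimum circuits and cocircuits in expected polynomial time.
\end{restatable}

Over each finite field this gives a dichotomy. The case $q=2$ is the conjecture of Geelen, Gerards, and Whittle, with randomization allowed.

\begin{restatable}{corollary}{cordichotomy}\label{cor:dichotomy}
Let $q$ be a power of a prime $p$ and let $\cM$ be a minor-closed class of $\GF(q)$-representable matroids. If $\cM$ contains all $\GF(p)$-representable matroids, then computing girth in $\cM$ is NP-hard. Otherwise, it has a Las Vegas algorithm with expected polynomial run-time.
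\end{restatable}

We do not obtain a deterministic polynomial-time algorithm, so the conjecture remains open if it is read as asking for one. Our deterministic bound is slightly superpolynomial.

\begin{restatable}{theorem}{thmdet}\label{thm:det}
For every tame class $\cM$, the girth and cogirth of a weighted $m$-element matroid in $\cM$ can be computed deterministically with $m^{O(\log\log m)}$ oracle calls and arithmetic operations.
\end{restatable}

\paragraph{Counting, Sampling, and Strength.}
Tameness is exactly the condition under which the three facts about graphs extend to a minor-closed class, the third with a logarithmic loss.

\begin{restatable}{theorem}{thmchar}\label{thm:char}
The following are equivalent for a minor-closed class $\cM$. In (2)--(5), $M$ ranges over the weighted members of $\cM$ with positive rank and $m\ge 2$ elements.
\begin{enumerate}[label=(\arabic*),itemsep=1pt]
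\item $\cM$ is tame.
\item There is a constant $d$ such that $M$ has at most $m^d$ minimum cocircuits.
\item For every $\alpha\ge1$, there is a constant $d$ such that $M$ has at most $m^d$ $\alpha$-minimum cocircuits.
\item There is a constant $C$ such that sampling each element $e$ independently with probability $\min\{1,Cw(e)\ln m/\lambda\}$ gives a spanning set of $M$ with probability at least $1-1/m$.
\item There is a constant $C$ such that $\lambda\le C\kappa\ln m$.
\end{enumerate}
\end{restatable}

Statement (4) is the counterpart of the sampling theorem for hedgegraphs in \cite{CCWZ25}. By Edmonds' base packing theorem \cite{Edm65}, statement (5) says that an unweighted member of a tame class has $\lfloor\lambda/(C\ln m)\rfloor$ disjoint bases. The cographic example above shows that the logarithm is needed.

\paragraph{Linear Codes.}
Over a finite field, the exponent in statement (3) can be taken linear in $\alpha$, as it is for cuts in graphs. We state this for codes. The \emph{matroid of a code} is the column matroid of a generator matrix, and its minors correspond to puncturing and shortening. The weight of a vector is the weight of its support.

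\begin{restatable}{theorem}{thmcodes}\label{thm:codes}
Let $\cM$ be a tame class and let $q$ be a prime power. There is a constant $C$ such that the following hold for every linear code over $\GF(q)$ whose matroid is in $\cM$. Here the code has a set $E$ of $m\ge2$ weighted coordinates, dimension $r\ge1$, and minimum distance $\lambda$.
\begin{enumerate}[label=(\arabic*),itemsep=1pt]
\item $r\lambda\le C\,w(E)\ln m$.
\item For every $\alpha\ge1$, at most $m^{C\alpha}$ codewords have weight at most $\alpha\lambda$.
\item For every fixed rational $\alpha\ge1$, the codewords within distance $\alpha\lambda$ of a given word can be listed in expected polynomial time.
\end{enumerate}
\end{restatable}

With unit weights, part (1) says that constant-rate codes in a proper minor-closed class over a prime field have distance $O(\log m)$. Nelson and van Zwam \cite{NvZ15} showed that such a class is not asymptotically good, relying on the structure theory announced in \cite{GGW15}. Part (1) is unconditional. For regular matroids, part (2) improves the bound $m^{O(\alpha^2)}$ of Gurjar and Vishnoi \cite{GV21}.

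\paragraph{Hedges over a Matroid.}
Partition the elements of $M$ into hedges, and let $f(A)$ be the rank of the union of the hedges in $A$. If $M$ is graphic, then $f$ is the hedgegraph polymatroid of \cite{CCWZ25}.

\begin{restatable}{corollary}{corhedge}\label{cor:hedge}
Fix a tame class $\cM$ and a positive integer $s$. If $M\in\cM$ and every hedge has positive weight and rank at most $s$, then a minimum-weight non-empty quotient of $f$ can be found in expected polynomial time.
\end{restatable}

\paragraph{Techniques.}
We work with circuits. The only deep input is a theorem of Geelen and Nelson \cite{GN15}, which implies that members of a tame class have density polynomial in their rank. We apply it twice. Applied to $\cM$, it shows that a union of $j$ near-minimum circuits has nullity polynomial in $j$. Applied to $\cM^*$, it then shows that the Venn diagram of these circuits has polynomially many non-empty cells. This is fewer than $2^j$ for large $j$. Hence the near-minimum circuits have bounded VC-dimension, and there are polynomially many of them.

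This count holds in every restriction of the matroid. Deleting a small random set therefore doubles the girth, and each further doubling needs about half the deletion rate of the previous one. The rates sum to the bound in the sampling theorem. Finally, a minimum circuit survives all the deletions with inverse polynomial probability. When it does, what remains is likely to have bounded nullity and can be searched exhaustively.

\subsection{Related Work}\label{sec:related}

Polynomial bounds on near-minimum circuits were known for graphic matroids \cite{Sub95} and cographic matroids \cite{KS96}. Gurjar, Thierauf, and Vishnoi \cite{GTV21} and Gurjar and Vishnoi \cite{GV21} extended them to regular matroids using Seymour's decomposition theorem. Random contraction gives such bounds for cocircuits under the average-degree hypothesis \cite{Kar98,CCZ26}. The cogirth algorithm of Geelen and Kapadia \cite{GK18} also uses random contraction, while their girth algorithm uses matchings with parity constraints. For hedgegraphs with hedges of unbounded rank, connectivity has a randomized quasi-polynomial algorithm \cite{GKP17} and no polynomial-time algorithm under ETH \cite{JLMPS23}.

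Several of our steps adapt earlier ideas. Davies, Hatzel, Knauer, McCarty, and Ueckerdt \cite{DHKMU25} combined a density bound with a packing argument on fundamental circuits to find short circuits in $\GF(q)$-representable matroids. Lemma~\ref{lem:nullity} is a weighted, representation-free argument of the same kind. Repeatedly doubling the girth by eliminating polynomially many short cycles is the method of Fenner, Gurjar, and Thierauf \cite{FGT16}. Khanna, Putterman, and Song \cite{KPS25} used circuit counting together with deletions that raise the girth to find bases in parallel. Searching for a light codeword inside a random set of coordinates is the idea of information-set decoding \cite{Pra62}. Our deterministic algorithm ends with a base packing step modeled on Karger's use of tree packings \cite{Kar00}. The main new ingredient is the bound on VC-dimension in Section~\ref{sec:counting}.

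\subsection{Preliminaries}\label{sec:prelim}

\paragraph{Matroids.}
We follow the notation of \cite{Oxl11}. The \emph{nullity} of $U\subseteq E$ is $\nu(U):=|U|-r(U)$. It is monotone in $U$, and removing an element that lies in a circuit of $U$ lowers it by one. It equals the rank of $(M|U)^*$. It also equals $r^*(E)-r^*(E\setminus U)$, where $r^*$ is the rank function of $M^*$. In particular, the strength of $M^*$ is the minimum of $w(U)/\nu(U)$ over dependent sets $U$ of $M$.

If $\nu(U)\le k$, then the circuits contained in $U$ can be listed in time $m^{k+O(1)}$. Indeed, let $Z\subseteq U$ be a circuit and $e\in Z$, and extend $Z-e$ to a base $B$ of $U$. Then $Z$ is the unique circuit of $B+e$, and this set is obtained from $U$ by removing at most $k-1$ elements.

\paragraph{Density.}
We use the following consequence of the main theorem of Geelen and Nelson.

\begin{theorem}[\cite{GN15}]\label{thm:GN}
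Let $a$ be a positive integer and let $\cM$ be a minor-closed class that does not contain all uniform matroids of rank $a+1$. Then either $\cM$ contains all $\GF(q)$-representable matroids for some prime power $q$, or there is an integer $c$ such that every rank-$r$ matroid in $\cM$ can be covered by at most $(r+1)^c$ sets of rank at most $a$.
\end{theorem}

A uniform matroid on $t$ elements and its dual are both minors of $U_{t+1,2t+2}$. Also, every $\GF(p)$-representable matroid is representable over each extension of $\GF(p)$. So for a tame class $\cM$, Theorem~\ref{thm:GN} gives positive integers $a$ and $c$ such that
\begin{equation}\label{eq:cover}
\text{every rank-$r$ matroid in $\cM\cup\cM^*$ is covered by at most $(r+1)^c$ sets of rank at most $a$.}
\end{equation}
For tame classes representable over a fixed finite field, one can take $a=1$, and \eqref{eq:cover} already follows from the growth rate theorem of Geelen, Kung, and Whittle \cite{GKW09}.

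\paragraph{Set Systems.}
A family $\mathcal F$ of subsets of $E$ \emph{shatters} $S\subseteq E$ if every subset of $S$ has the form $S\cap Z$ with $Z\in\mathcal F$. By the Sauer--Shelah lemma \cite{Sau72,She72}, if $\mathcal F$ shatters no set of size $d$, then $|\mathcal F|\le\sum_{i<d}\binom mi\le m^d$.

\paragraph{Conventions.}
In the lemmas below, $\cM$ is a fixed tame class and $a,c$ are as in \eqref{eq:cover}. The matroid $M\in\cM$ has ground set $E$, positive weights $w$, and \emph{at most} $m$ elements, where $m\ge2$. The number $g>0$ is \emph{any lower bound} on the weights of the circuits of $M$. These conventions let us apply the lemmas to minors of $M$ with the same $m$ and a different $g$.

\section{Counting Near-Minimum Circuits}\label{sec:counting}

This section shows that $M$ has polynomially many circuits of weight $O(g)$. The first step is to bound the nullity of a light set independently of $m$.

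\begin{lemma}\label{lem:nullity}
There is a positive integer $b$, depending only on $\cM$, such that for every $\beta\ge2$, every set $U\subseteq E$ with $w(U)\le\beta g$ has $\nu(U)\le\beta^b$.
\end{lemma}
\begin{proof}
Let $B$ be a base of $U$. Let $F$ be the set of elements of $U\setminus B$ of weight at most $g/(2a+2)$, and let $n:=|F|$. At most $(2a+2)\beta$ elements of $U$ are heavier than this, so
\[
\nu(U)=|U\setminus B|\le n+(2a+2)\beta.
\]
It suffices to show that $n=O(\beta^{2c})$, and we may assume that $n\ge a+1$.

Consider a set $A\subseteq F$ of size $a+1$. We have $\nu(B\cup A)=a+1$ and $w(A)\le g/2$. Hence every circuit in $B\cup A$ has weight at least $g/2$ inside $B$. In particular, $B\ne\emptyset$.

Let $h:=\lceil2\beta(a+2)\ln n\rceil$. Draw elements of $B$ independently, with probabilities proportional to their weights, in $a+1$ rounds of $h$ draws each. Let $S$ be the set of drawn elements. Suppose that at the start of a round the undrawn elements of $B\cup A$ contain a circuit, and fix one such circuit. Each draw hits it with probability at least $1/(2\beta)$. So the round lowers the nullity of the undrawn part of $B\cup A$, except with probability at most $e^{-h/(2\beta)}\le n^{-(a+2)}$. It follows that
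\[
\Pr[(B\setminus S)\cup A\text{ is dependent}]\le(a+1)n^{-(a+2)}\le n^{-(a+1)}.
\]
There are fewer than $n^{a+1}$ choices of $A$. Thus, for some outcome $S$, every $(a+1)$-subset of $F$ is independent in the minor $N:=(M|U)/(B\setminus S)$.

The matroid $N$ has rank $|S|\le(a+1)h$, and each of its sets of rank at most $a$ contains at most $a$ elements of $F$. By \eqref{eq:cover},
\[
n\le a\,((a+1)h+1)^c=O\big((\beta\ln n)^c\big).
\]
Since $(\ln n)^c=O(\sqrt n)$, we conclude that $n=O(\beta^{2c})$.
\end{proof}

The next lemma applies the density bound to the dual. Given sets $Z_1,\dots,Z_j$, the \emph{pattern} of an element $e$ is $\{i\in[j]:e\in Z_i\}$.

\begin{lemma}\label{lem:patterns}
Let $\alpha\ge2$ and let $Z_1,\dots,Z_j$ be circuits of weight at most $\alpha g$. Then the elements of $U:=Z_1\cup\dots\cup Z_j$ have at most $((\alpha j)^b+1)^c(j+1)^a$ distinct patterns.
\end{lemma}
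\begin{proof}
Let $N:=(M|U)^*\in\cM^*$. By Lemma~\ref{lem:nullity}, its rank is $\nu(U)\le(\alpha j)^b$. By \eqref{eq:cover}, the set $U$ is covered by at most $((\alpha j)^b+1)^c$ sets of rank at most $a$ in $N$. We show that each such set $P$ contributes at most $(j+1)^a$ patterns.

Each $Z_i$ is a cocircuit of $N$, so $H_i:=U\setminus Z_i$ is a hyperplane of $N$. For $e\in P$, define
\[
P_e:=P\cap\bigcap_{i:\,e\in H_i}H_i .
\]
We have $e\in H_i$ if and only if $P_e\subseteq H_i$. Thus $P_e$ determines the pattern of $e$. Now form $P_e$ from $P$ by intersecting with one hyperplane at a time. Every intermediate set is a flat of $N|P$, so every step that changes the set lowers its rank. At most $a$ steps do so. Hence $P_e$ is the intersection of $P$ with at most $a$ of the sets $H_1,\dots,H_j$, which leaves at most $(j+1)^a$ possibilities.
\end{proof}

\begin{lemma}\label{lem:count}
For every $\alpha\ge2$, there is an integer $d(\alpha)$, depending only on $\alpha$ and $\cM$, such that $M$ has at most $m^{d(\alpha)}$ circuits of weight at most $\alpha g$.
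\end{lemma}
\begin{proof}
Choose $j$ such that $2^j-1>((\alpha j)^b+1)^c(j+1)^a$, and let $d(\alpha):=2^j$. Suppose that the circuits of weight at most $\alpha g$ shatter a set $S$ of size $2^j$. Write $S=\{e_I:I\subseteq[j]\}$. For each $i\in[j]$, pick such a circuit $Z_i$ with $Z_i\cap S=\{e_I:i\in I\}$. Then $e_I$ has pattern $I$. So the union of the $Z_i$ has $2^j-1$ distinct patterns, contradicting Lemma~\ref{lem:patterns}. The Sauer--Shelah lemma now gives the bound.
\end{proof}

From here on we write $d_0:=d(2)$.

\section{Sampling and Strength}\label{sec:sampling}

This section derives the sampling theorem from Lemma~\ref{lem:count} and proves Theorem~\ref{thm:char}. For $\theta\ge0$, a \emph{$\theta$-sample} is a random subset of $E$ that contains each element $e$ independently with probability $1-\exp(-\theta w(e))$. It misses a set $Z$ with probability exactly $e^{-\theta w(Z)}$, and it contains at most $\theta w(Z)$ elements of $Z$ in expectation. A union of independent samples is a sample whose parameter is the sum of their parameters.

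\begin{lemma}\label{lem:sample}
If $X$ is a $\theta$-sample, then $\Pr[E\setminus X\text{ is dependent}]\le4m^{d_0}e^{-g\theta/2}$.
\end{lemma}
\begin{proof}
Write the claimed bound as $e^{-u}$. We may assume that $u>0$. For $i\ge0$, let
\[
\theta_i:=\frac{d_0\ln m+(i+1)\ln2+u}{2^ig}.
\]
Then $\sum_i\theta_i=(2d_0\ln m+4\ln2+2u)/g=\theta$. So we can generate $X$ as the union of independent $\theta_i$-samples $X_i$. Let $R_i:=E\setminus(X_0\cup\dots\cup X_{i-1})$, and call $R_i$ \emph{good} if all its circuits have weight at least $2^ig$. The set $R_0=E$ is good.

Condition on a good $R_i$. By Lemma~\ref{lem:count} applied to $M|R_i$ with lower bound $2^ig$, at most $m^{d_0}$ circuits in $R_i$ have weight less than $2^{i+1}g$. The set $R_{i+1}$ is good unless $X_i$ misses one of them, which has probability at most
\[
m^{d_0}\exp(-\theta_i2^ig)=2^{-(i+1)}e^{-u}.
\]
Hence all the sets $R_i$ are good with probability at least $1-e^{-u}$. A good set $R_i$ with $2^ig>w(E)$ is independent, and it contains $E\setminus X$.
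\end{proof}

As a consequence, nullity is at most linear in weight, up to a logarithmic factor. For graphic matroids this is a form of the Moore bound.

\begin{lemma}\label{lem:moore}
There is an integer $C_0$, depending only on $\cM$, such that $\nu(U)\le C_0\,w(U)\ln m/g$ for every $U\subseteq E$.
\end{lemma}
\begin{proof}
Let $X$ be a $\theta$-sample with $\theta:=(2/g)\ln(16m^{d_0})$. By Lemma~\ref{lem:sample}, the set $E\setminus X$ is independent with probability at least $3/4$. By Markov's inequality, $|X\cap U|\le2\theta w(U)$ with probability at least $1/2$. For an outcome with both properties, $\nu(U)\le|X\cap U|\le2\theta w(U)$.
\end{proof}

We can now prove the characterization.

\thmchar*
\begin{proof}
Suppose that $\cM$ is tame. We apply the lemmas to $M^*$, which lies in the tame class $\cM^*$, with $g=\lambda$. Lemma~\ref{lem:count} gives (2) and (3), and Lemma~\ref{lem:moore} gives (5). For (4), note that $X$ spans $M$ if and only if $E\setminus X$ is independent in $M^*$. Take $C:=2d_0+6$ and $\theta:=C\ln m/\lambda$. The sample in (4) picks each element with at least the probability that a $\theta$-sample does. By Lemma~\ref{lem:sample}, it fails to span with probability at most $4m^{-3}\le1/m$.

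Now suppose that $\cM$ is not tame. We claim that $\cM$ contains a sequence of unit-weight matroids with $m\to\infty$, rank at least $m/2$, cogirth at least $\sqrt m$, and $m^{\omega(1)}$ minimum cocircuits. Such a sequence violates (2) and (3). It violates (5) since $\kappa\le2$. It violates (4) since the sample has expected size $O(\sqrt m\ln m)$, while a spanning set has at least $m/2$ elements.

If $\cM$ contains all uniform matroids, take $U_{n,2n}$. It has cogirth $n+1$ and $\binom{2n}{n+1}$ minimum cocircuits.

Otherwise $\cM$ contains all $\GF(p)$-representable matroids for some prime $p$. Take the matroid of the Reed--Muller code of polynomials of degree at most $(p-1)s$ on $\GF(p)^{2s}$. This code has length $m=p^{2s}$ and minimum distance $p^s$ \cite{KLP68}. Its dimension is at least $m/2$, because at least half of the monomials with all exponents below $p$ have degree at most $(p-1)s$. The indicator of an $s$-dimensional subspace is $\prod_{i=1}^s(1-\ell_i^{p-1})$ for suitable linear forms $\ell_i$, so it is a codeword of minimum weight. There are at least $p^{s^2}=m^{s/2}$ such subspaces, and each is a minimum cocircuit.\end{proof}

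\section{Computing Girth and Cogirth}\label{sec:algorithm}

This section proves Theorem~\ref{thm:main} and its corollaries. We need to control the complement of a sample even on the rare event that the sample misses a minimum circuit. The next lemma does this by tolerating a bounded nullity in exchange for a much smaller failure probability.

\begin{lemma}\label{lem:tail}
For every positive integer $A$, there are constants $k$ and $K$, depending only on $A$ and $\cM$, such that a $\theta$-sample $X$ with $g\theta\ge K\ln m$ satisfies $\Pr[\nu(E\setminus X)>k]\le e^{-Ag\theta}$.
\end{lemma}
\begin{proof}
Let $\beta:=8A$ and $k:=\beta^b$. Call a circuit \emph{short} if its weight is at most $\beta g$. Write $X=X'\cup X''$ for independent $(\theta/2)$-samples $X'$ and $X''$. Let $U$ be the union of the short circuits that $X'$ misses.

We first bound the probability that $w(U)>\beta g$. In that event, pick short circuits missed by $X'$ one at a time, each not contained in the union of the earlier ones. Stop as soon as their union has weight more than $\beta g$. Each pick raises the nullity of the union. Before the last pick the nullity is at most $k$, by Lemma~\ref{lem:nullity}. So at most $k+1$ circuits are picked. Lemma~\ref{lem:count} and a union bound give
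\[
\Pr[w(U)>\beta g]\le m^{(k+1)d(\beta)}e^{-\beta g\theta/2}.
\]

Now fix $X'$ with $w(U)\le\beta g$. By Lemma~\ref{lem:nullity}, there is a set $Y\subseteq U$ with $|Y|\le k$ such that $U\setminus Y$ is independent. The set $R:=E\setminus(X'\cup Y)$ contains no short circuit. We apply Lemma~\ref{lem:sample} to $M|R$ with lower bound $\beta g$. It shows that $R\setminus X''$ is independent, except with probability $4m^{d_0}e^{-\beta g\theta/4}$. If it is independent, then $\nu(E\setminus X)\le|Y|\le k$.

The two failure probabilities sum to at most $(m^{(k+1)d(\beta)}+4m^{d_0})e^{-2Ag\theta}$. This is at most $e^{-Ag\theta}$ when $K$ is large enough.
\end{proof}

To obtain an algorithm that never errs, we correlate many samples so that every light set is certain to be missed by one of them. For a threshold $\Lambda>0$, define the rounded weights $\hat w(e):=\lceil m\,w(e)/\Lambda\rceil$. They satisfy
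\begin{equation}\label{eq:round}
\hat w(Z)\le2m\quad\text{for every $Z\subseteq E$ with }w(Z)\le\Lambda.
\end{equation}

\begin{lemma}\label{lem:cover}
For every fixed $\alpha\ge1$, there are a constant $k$ and a randomized polynomial-time procedure with the following properties. Given $M$, $w$, and $\Lambda>0$, it either reports failure or returns a family $\cR$ of sets of nullity at most $k$ such that every set of weight at most $\Lambda$ is contained in a member of $\cR$. If $\Lambda\le2\alpha g$, then it reports failure with probability at most $1/2$.
\end{lemma}
\begin{proof}
Let $k$ and $K$ be given by Lemma~\ref{lem:tail} for $A:=\lceil16\alpha\rceil$. Let $t=O(\log m)$ be an even integer with $t\ge16\alpha K\ln m$ and $t\ge4\ln(8m)$. For $i\in[t]$ and $e\in E$, pick $u_{i,e}\in\{0,\dots,4m-1\}$ independently and uniformly. For $s\in\{0,\dots,4m-1\}$ and $T\subseteq[t]$ with $|T|=t/2$, define
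\[
X_{i,s}:=\{e\in E:(u_{i,e}+s)\bmod 4m<\hat w(e)\}
\qquad\text{and}\qquad
R_{T,s}:=E\setminus\bigcup_{i\in T}X_{i,s}.
\]
Let $\cR$ consist of all the sets $R_{T,s}$. There are at most $4m\cdot2^t=m^{O(1)}$ of them. The procedure reports failure if one of them has nullity more than $k$, and otherwise returns $\cR$.

We check that the covering property holds for every outcome. Let $w(Z)\le\Lambda$. By \eqref{eq:round}, for each $i$ the set $X_{i,s}$ meets $Z$ for at most $2m$ of the $4m$ values of $s$. So for some $s$, at most $t/2$ of the sets $X_{1,s},\dots,X_{t,s}$ meet $Z$. Then $Z\subseteq R_{T,s}$ for a suitable $T$.

Next, suppose that $\Lambda\le2\alpha g$, and fix $T$ and $s$. The events $e\in X_{i,s}$ are independent over all pairs $(i,e)$. Each has probability at least
\[
\min\{1,w(e)/(4\Lambda)\}\ge1-\exp(-w(e)/(4\Lambda)).
\]
Hence $\bigcup_{i\in T}X_{i,s}$ can be coupled to contain a $\theta$-sample with $\theta:=t/(8\Lambda)$. We have $g\theta\ge t/(16\alpha)\ge K\ln m$. So Lemma~\ref{lem:tail} gives $\Pr[\nu(R_{T,s})>k]\le e^{-t}$. The procedure therefore fails with probability at most $4m(2/e)^t\le4m\,e^{-t/4}\le1/2$.
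\end{proof}

The main theorem follows by searching over $\Lambda$.

\thmmain*
\begin{proof}
An oracle for $M$ yields an oracle for $M^*$, and $\cM^*$ is tame. So it suffices to treat circuits. We may assume that $E$ is dependent. Let $g$ be the girth. Compute the least value $w_0$ such that $\{e:w(e)\le w_0\}$ is dependent. Then $w_0\le g\le mw_0$.

We try $\Lambda=w_0,2w_0,4w_0,\dots$ in turn. For each value, we repeat the procedure of Lemma~\ref{lem:cover} until it returns a family $\cR$, and we list the circuits in each member of $\cR$. The listing takes polynomial time, since the members have nullity at most $k$. It finds every circuit of weight at most $\Lambda$. We stop at the first $\Lambda$ for which there is such a circuit, and at that point we know $g$.

Only $O(\log m)$ values are tried, and all of them are less than $2g$. So each needs at most two repetitions in expectation. One more round with $\Lambda=\alpha g$ lists all $\alpha$-minimum circuits.
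\end{proof}

We turn to the two corollaries.

\cordichotomy*
\begin{proof}
The minimum distance problem is NP-hard over every finite field \cite{Var97,CW12}. It is the girth problem for the column matroid of a parity-check matrix. This gives the first case. In the second case, $\cM$ omits a $\GF(p)$-representable matroid. It also omits $U_{2,q+2}$ and the projective plane over $\GF(p')$ for every prime $p'\ne p$, since these are not $\GF(q)$-representable. Thus $\cM$ is tame and Theorem~\ref{thm:main} applies.
\end{proof}

\corhedge*
\begin{proof}
Keep a base of each hedge and delete its other elements. This leaves $f$ unchanged, and each hedge now has at most $s$ elements. For a cocircuit $Z$, let $Q(Z)$ be the set of hedges that meet $Z$. The other hedges lie in the hyperplane $E\setminus Z$, so they span no hedge of $Q(Z)$. Hence $Q(Z)$ is a non-empty quotient. Conversely, the hedges outside a non-empty quotient $Q$ lie in a hyperplane, so $Q\supseteq Q(Z)$ for some cocircuit $Z$.

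Give each element the weight of its hedge. Then the weight of $Q(Z)$ lies between $w(Z)/s$ and $w(Z)$. So a cocircuit $Z$ that minimizes the weight of $Q(Z)$ is $s$-minimum, and Theorem~\ref{thm:main} lists it.
\end{proof}

\section{Linear Codes}\label{sec:codes}

This section sharpens the counting bound over finite fields. The extra fact available here is that a set of nullity $k$ supports only $q^k$ codewords.

\thmcodes*
\begin{proof}
Let $H$ be a parity-check matrix and let $M$ be its column matroid. Then $M$ lies in the tame class $\cM^*$, has girth $g=\lambda$, and has $\nu(E)=r$. Exactly $q^{\nu(R)}$ codewords are supported inside a set $R\subseteq E$. Part (1) is Lemma~\ref{lem:moore} with $U=E$.

For part (2), let $X$ be a $\theta$-sample with $\theta:=(2/g)\ln(16m^{d_0})$, and let $\ell:=\alpha g\theta=O(\alpha\ln m)$. Consider a codeword with support $Z$, where $w(Z)\le\alpha g$. As in the proof of Lemma~\ref{lem:moore}, with probability at least $1/4$ the set $E\setminus X$ is independent and $|X\cap Z|\le2\ell$. In that event, $E\setminus(X\setminus Z)$ has nullity at most $2\ell$. The random sets $X\setminus Z$ and $X\cap Z$ are independent, so
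\[
\Pr[X\cap Z=\emptyset\text{ and }\nu(E\setminus X)\le2\ell]
=\Pr[X\cap Z=\emptyset]\cdot\Pr[\nu(E\setminus(X\setminus Z))\le2\ell]\ge e^{-\ell}/4.
\]
For each outcome of $X$, the event on the left holds for at most $q^{2\ell}$ codewords. Summing over the codewords of weight at most $\alpha g$ shows that there are at most $4e^{\ell}q^{2\ell}=m^{O(\alpha)}$ of them.

For part (3), let $y$ be the given word. Compute $g$ by Theorem~\ref{thm:main}, and obtain $\cR$ from Lemma~\ref{lem:cover} with $\Lambda=\alpha g$. If $x$ is a codeword within distance $\alpha g$ of $y$, then $z:=y-x$ solves $Hz=Hy$ and is supported inside some $R\in\cR$. For each $R$, this linear system has at most $q^k$ solutions supported inside $R$. We list them by Gaussian elimination and keep those of weight at most $\alpha g$.
\end{proof}

\section{A Deterministic Algorithm}\label{sec:det}

This section proves Theorem~\ref{thm:det}. We replace each doubling step of Lemma~\ref{lem:sample} by a search over an explicit family of polynomial size. After $O(\log\log m)$ steps, the girth is large enough for a base packing to finish the job.

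The family comes from walks on expanders. We use the following facts \cite{AFWZ95,HLW06}. For every fixed $\sigma>0$, there are explicit regular multigraphs of constant degree on $\Z_N^2$, one for each $N$, whose non-trivial normalized eigenvalues have absolute value at most $\sigma$. Consider a $t$-step random walk from a uniform vertex, and a vertex set of density $\mu$. The walk stays inside the set with probability at most $(\mu+\sigma)^t$. If $\mu>6\sigma$, then this probability is also at least $\mu(\mu-2\sigma)^t$.

\begin{lemma}\label{lem:hitting}
Fix a rational $\delta\in(0,1]$. Given $w$ and $\Lambda>0$, one can construct in deterministic polynomial time a family $\cH$ of subsets of $E$ with the following property. Let $Y\subseteq E$ have weight at most $2\Lambda$. Let $\cC$ be a collection of at most $m^{d_0}$ subsets of $E\setminus Y$, each of weight at least $\delta\Lambda$. Then some member of $\cH$ misses $Y$ and meets every member of $\cC$.
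\end{lemma}
\begin{proof}
Pick a prime $N=O(m)$ with $N\ge12m/\delta$, and identify $E$ with a subset of $\Z_N$. Let $p(e)$ be $\min\{w(e)/\Lambda,\delta\}/12$, rounded up to a multiple of $1/N$. For a \emph{seed} $(x,y)\in\Z_N^2$, let
\[
S(x,y):=\{e\in E:(xe+y)\bmod N<Np(e)\}.
\]
For a uniform seed, the events $e\in S(x,y)$ are pairwise independent and have probabilities $p(e)$. We have $p(Y)\le(2+\delta)/12\le1/4$. So the seeds whose set misses $Y$ have density $\mu\ge3/4$.

Let $Z\in\cC$. We have $p(Z)\ge\delta/12$, and $p(e)\le\delta/6$ for every $e$. So some $Z'\subseteq Z$ has $\delta/12\le p(Z')\le1/4$. By pairwise independence, the probability that $S(x,y)$ misses $Y$ and contains exactly one element of $Z'$ is at least
\[
\sum_{e\in Z'}p(e)\big(1-p(Z')-p(Y)\big)\ge\delta/24.
\]
Let $\sigma:=\delta/100$. Then the seeds whose set misses $Y\cup Z$ have density at most $\mu-4\sigma$.

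For each $t$-step walk on the expander, put into $\cH$ the union of the sets $S(x,y)$ along the walk. For a random walk, this union misses $Y$ with probability at least $\frac34(\mu-2\sigma)^t$. For each $Z\in\cC$, it misses $Y\cup Z$ with probability at most $(\mu-3\sigma)^t\le(1-\sigma)^t(\mu-2\sigma)^t$. Choose $t=O(\log m)$ with $m^{d_0}(1-\sigma)^t<3/4$. By a union bound, some walk has the required property. The number of walks is $N^2\cdot2^{O(t)}=m^{O(1)}$.
\end{proof}

We also use Edmonds' base packing theorem \cite{Edm65}, applied to the dual of a matroid $M'$ after making $u(e)$ parallel copies of each element $e$. It states that the following are equivalent:
\begin{itemize}[itemsep=1pt]
\item $u(U)\ge m\,\nu(U)$ for every subset $U$ of the ground set of $M'$;
\item $M'$ has bases $B_1,\dots,B_m$, not necessarily distinct, such that each element $e$ lies outside at most $u(e)$ of them.
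\end{itemize}
When every $u(e)$ is at most $m$, the matroid union algorithm finds such bases in polynomial time if they exist.

\thmdet*
\begin{proof}
By duality it suffices to compute the girth $g$. Let $Z$ be a circuit of weight $g$. As in the proof of Theorem~\ref{thm:main}, one of $O(\log m)$ explicit values $\Lambda$ satisfies $g\le\Lambda<2g$. Fix this value. Let $D:=2^b$ and $\varepsilon:=1/(D+1)$, and let $\cH$ be given by Lemma~\ref{lem:hitting} with $\delta:=\varepsilon/2$. We first show that suitable choices exist, and then describe the search for them.

\emph{Enlarging the circuit.} Start with $Y:=Z$. While $M/Y$ has a circuit of weight less than $\varepsilon g$, add that circuit to $Y$. Each addition raises $\nu(Y)$ by one. After $D$ additions we would have $w(Y)\le2g$ and $\nu(Y)=D+1$, contradicting Lemma~\ref{lem:nullity}. So the process stops earlier. At the end, $w(Y)\le2g$, $\nu(Y)\le D$, and every circuit of $M/Y$ has weight at least $\varepsilon g\ge\delta\Lambda$.

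\emph{Doubling the girth.} We choose sets $X_1,X_2,\ldots\in\cH$, all disjoint from $Y$, such that every circuit of $(M/Y)\setminus(X_1\cup\dots\cup X_i)$ has weight at least $2^i\varepsilon g$. This holds for $i=0$. If it holds for $i$, then by Lemma~\ref{lem:count} this minor has at most $m^{d_0}$ circuits of weight less than $2^{i+1}\varepsilon g$. Lemma~\ref{lem:hitting} gives a set $X_{i+1}$ that meets all of them and misses $Y$. Let $L:=\lceil\log_2(\varepsilon^{-1}\ln m)\rceil$ and $X:=X_1\cup\dots\cup X_L$. Then every circuit of $(M/Y)\setminus X$ has weight at least $g\ln m$.

\emph{Packing.} Choose $Y_0\subseteq Y$ with $|Y_0|\le D$ such that $Y\setminus Y_0$ is independent, and let $M':=M\setminus(X\cup Y_0)$. A circuit of $M'$ is not contained in $Y$, so its part outside $Y$ is dependent in $(M/Y)\setminus X$. Hence it has weight at least $g\ln m$. By Lemma~\ref{lem:moore} applied to $M'$, every subset $U$ of its ground set satisfies
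\[
\nu(U)\le C_0\,w(U)/g\le2C_0\,\hat w(U)/m.
\]
Let $u(e):=\min\{m,2C_0\hat w(e)\}$. Then $u(U)\ge m\,\nu(U)$. To see this, apply the displayed inequality to the elements of $U$ with $u(e)<m$, and note that each other element adds at most one to the nullity. So $M'$ has bases $B_1,\dots,B_m$ as in the packing theorem.

By \eqref{eq:round}, we have $u(Z)\le4C_0m$. Hence, for any such bases, some $B_i$ omits at most $4C_0$ elements of $Z\setminus Y_0$. For this base, $|Z\setminus B_i|\le D+4C_0$.

\emph{The search.} The algorithm tries every candidate $\Lambda$, every $L$-tuple of members of $\cH$, and every set $Y_0$ of at most $D$ elements. For each choice, it computes bases $B_1,\dots,B_m$ of the resulting matroid $M'$ if they exist. It then lists the circuits of $M$ in $B_i\cup P$, for every $i$ and every set $P$ of at most $D+4C_0$ elements. These sets have bounded nullity, and for the right choices one of them contains $Z$. So the lightest circuit found has weight $g$. The number of operations is $m^{O(L)}=m^{O(\log\log m)}$.
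\end{proof}

\section{Conclusion}\label{sec:conclusion}

Among minor-closed classes of matroids, uniform matroids and projective geometries are the only obstructions to the counting and sampling theorems for graph cuts. In every class that avoids them, girth and cogirth can be computed in expected polynomial time. Our proofs need only a bound on the density of the class and of its dual. Two questions remain. (1) Can the run-time in Theorem~\ref{thm:det} be made polynomial? This would settle the deterministic form of the conjecture of Geelen, Gerards, and Whittle. (2) Is the number of $\alpha$-minimum circuits $m^{O(\alpha)}$ in every tame class, as it is over a fixed finite field?

\end{document}
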